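# Derived invariance of Hodge numbers in dimension five and beyond

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that derived equivalent smooth projective complex fivefolds have isomorphic rational Hodge structures, and hence the same Hodge numbers. In any dimension $n$, we prove the invariance of all Hodge numbers for varieties of maximal Albanese dimension, of Kodaira dimension at least $n-1$, or with $c_1^{n-1}\neq0$. We also prove the invariance of all $h^{p,0}$ in Kodaira dimension at least $n-5$. The proofs rest on two theorems about arbitrary derived equivalences. The Chern number $c_1c_{n-1}$ is a derived invariant, and every equivalence is generically a family of equivalences between varieties with torsion canonical bundle.

## 1. Introduction

Throughout, $X$ and $Y$ are connected smooth projective complex varieties with a $\mathbb C$-linear exact equivalence $D^b(X)\simeq D^b(Y)$. They have the same dimension $n$. A conjecture attributed to Kontsevich predicts that $h^{p,q}(X)=h^{p,q}(Y)$. Orlov's conjecture on motives [Or] predicts moreover that $H^k(X,\mathbb Q)\cong H^k(Y,\mathbb Q)$ as Hodge structures.

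### Previous results

* The Hodge numbers agree for $n\le3$ by Popa and Schnell [PS], who proved the invariance of $h^{1,0}$ for all $n$. They agree for $n=4$ by [Ab1] and the signature argument reported by Antieau [An].
* The sums $\sum_{p-q=k}h^{p,q}$ are always invariant. Abuaf proved the invariance of $\sum_{p-q=k}(-1)^qh^{p,q}$ for $k\equiv n \pmod 2$ [Ab2], and of $h^{2,0}$ [Ab3].
* The Hodge numbers of fivefolds with trivial canonical bundle are invariant [Ab2]. For general fivefolds the results above leave $h^{1,1}$ and $h^{2,2}$ undetermined. An example in [Ab2] shows that the signatures cannot separate them.
* In arbitrary dimension, all Hodge numbers agree when $\omega_X$ or $\omega_X^{-1}$ is big, by Kawamata [Kaw] and motivic integration. They also agree for abelian varieties [HN], hyperkähler varieties [Ta], and direct factors of holomorphic symplectic varieties [Ab3].
* The numbers $h^{p,0}$ agree when $X$ has maximal Albanese dimension [CP], or when its general Albanese fibre is of general type [CLP].

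### New results

**Theorem A.** *If $n=5$, then $H^k(X,\mathbb Q)\cong H^k(Y,\mathbb Q)$ as Hodge structures for every $k$. In particular, $X$ and $Y$ have the same Hodge numbers and the same Picard number.*

Let $\nu(X)$ be the largest $k$ such that $c_1(X)^k\ne0$ in $H^{2k}(X,\mathbb Q)$. Write $\kappa$ for the Iitaka dimension, and put
$$\ell(X)=\max\{\kappa(\omega_X),\ \kappa(\omega_X^{-1}),\ \nu(X)\}.$$
No minimality or nefness is assumed below.

**Theorem B.** *Let $n$ be arbitrary. Then $h^{p,q}(X)=h^{p,q}(Y)$ for all $p,q$ in each of the following cases:*

1. *$\ell(X)\ge n-1$;*
2. *$X$ has maximal Albanese dimension or, more generally, $\omega_X$ or $\omega_X^{-1}$ is big on the general fibre of the Albanese map.*

**Theorem C.** *If $\ell(X)\ge n-5$, then $h^{p,0}(X)=h^{p,0}(Y)$ for all $p$. This applies to every sixfold with $c_1(X)\neq0$ in $H^2(X,\mathbb Q)$.*

These follow from two theorems that need no hypothesis on $X$.

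**Theorem D.** $\displaystyle\int_Xc_1c_{n-1}=\int_Yc_1c_{n-1}$.

**Theorem E.** *There are dense open sets $U\subset X$ and $V\subset Y$, a smooth affine variety $B$, and smooth projective morphisms $f:U\to B$ and $g:V\to B$ with connected fibres $X_b,Y_b$, such that:*

1. *the kernel of the equivalence, restricted to $U\times V$, is the pushforward of an invertible relative kernel on $U\times_BV$, so that $D^b(X_b)\simeq D^b(Y_b)$ for all $b$;*
2. *$X_b$ and $Y_b$ have torsion canonical bundles;*
3. *their dimension $d$ satisfies $d\le n-\ell(X)$.*

We do not settle the conjecture in general. Section 8 describes what remains in dimension six.

The study of the support of the kernel goes back to Kawamata [Kaw]. Relative kernels for canonical and irregular fibrations were studied in [To, LO, CL]. Lemma 4.1(2) is an isotypic form of the signature argument of [An, Ab2]. The proof of Theorem B follows Batyrev's use of $p$-adic integration [Ba], together with the treatment of dual abelian fibrations by Groechenig, Wyss and Ziegler [GWZ].

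## 2. Lifting the kernel

All functors are derived, and we omit obvious pullbacks from the notation. Let $P\in D^b(X\times Y)$ be the kernel of the equivalence, $Q$ the kernel of its inverse, and $Z=\operatorname{Supp}P$. We use the following standard facts [Hu, Chapters 5 and 6].

* The convolutions $Q\circ P$ and $P\circ Q$ are the structure sheaves of the diagonals.
* $Q$ is the transpose of $P^\vee\otimes\omega_X[n]\cong P^\vee\otimes\omega_Y[n]$. Hence its support is the transpose of $Z$, and there is an isomorphism $\theta:P\otimes\omega_X\to P\otimes\omega_Y$.
* The projections $Z\to X$ and $Z\to Y$ are surjective with connected fibres.

For $X_1,X_2\in\{X,Y\}$, consider the $\mathbb G_m$-torsor
$$\pi:T_{X_1X_2}=\bigl\{(x_1,x_2,t)\ :\ t:\omega_{X_1}|_{x_1}\xrightarrow{\ \sim\ }\omega_{X_2}|_{x_2}\bigr\}\longrightarrow X_1\times X_2 .$$
Over the diagonal, $T_{XX}$ is $X\times\mathbb G_m$. For $s\in\mathbb C^*$ write $\Delta_s=X\times\{s\}\subset T_{XX}$, and similarly for $Y$.

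The variety $T_{123}=T_{X_1X_2}\times_{X_2}T_{X_2X_3}$ has two projections $p_{12},p_{23}$ and a composition map $p_{13}$ to $T_{X_1X_3}$. All three maps are smooth. For bounded coherent complexes $E$ on $T_{X_1X_2}$ and $E'$ on $T_{X_2X_3}$ with complete supports, put
$$E'\star E=p_{13*}(p_{12}^*E\otimes p_{23}^*E').$$
This is again bounded and coherent, with complete support. Base change and the projection formula give $\pi_*(E'\star E)\cong\pi_*E'\circ\pi_*E$.

**Lemma 2.1.** *There are $\widetilde P\in D^b(T_{XY})$ and $\widetilde Q\in D^b(T_{YX})$, with supports finite over $X\times Y$ and $Y\times X$, such that $\pi_*\widetilde P\cong P$ and $\pi_*\widetilde Q\cong Q$. Moreover*
$$\widetilde Q\star\widetilde P\cong\mathcal O_{\Delta_s},\qquad \widetilde P\star\widetilde Q\cong\mathcal O_{\Delta_{s'}}$$
*for some $s,s'\in\mathbb C^*$.*

*Proof.* Put $L=\omega_X\otimes\omega_Y^{-1}$. View $\theta$ as a map $P\otimes L\to P$, and $t$ as a trivialization of $\pi^*L$. Define
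$$\widetilde P=\operatorname{Cone}\bigl(t-\theta:\pi^*(P\otimes L)\to\pi^*P\bigr).$$
Work on an affine open set where $L$ is trivial, and let $M$ be a cohomology module of $P$. The map $t-\theta$ on $M[t,t^{-1}]$ is injective. Its cokernel is $M$, with $t$ acting by $\theta$. Hence the natural map $P\to\pi_*\widetilde P$ is an isomorphism. Both $\theta$ and $\theta^{-1}$ satisfy monic equations on $M$, so the support of $\widetilde P$ is finite over $X\times Y$. Construct $\widetilde Q$ in the same way.

We have $\pi_*(\widetilde Q\star\widetilde P)\cong\mathcal O_\Delta$. Since $\pi$ is affine, $\widetilde Q\star\widetilde P$ is a sheaf on $X\times\mathbb G_m$, given by $\mathcal O_X$ with an invertible action of $t$. This action is a constant $s$, because $X$ is projective and connected. The other composition is treated identically. ∎

Put $\widetilde Z=\operatorname{Supp}\widetilde P$, with its reduced structure. It is projective and surjects onto $Z$. On $\widetilde Z$, the map $t$ identifies the pullbacks of $\omega_X$ and $\omega_Y$.

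## 3. The Chern number $c_1c_{n-1}$

For $m\in\mathbb Z$, put
$$H_m(X)=\bigoplus_{p,q}H^q(X,\Omega_X^p\otimes\omega_X^m),$$
with parity $p+q$. Let $D_X$ act by $p$ on the $(p,q)$ summand.

Let $x_i$ be the Chern roots of $X$. Differentiating $\prod_i(1-ye^{-x_i})$ at $y=1$ gives
$$\sum_p(-1)^pp\,\operatorname{ch}(\Omega^p_X)\operatorname{td}(X)=-\sum_i\frac{x_i}{e^{x_i}-1}\prod_{j\ne i}x_j=-c_{n-1}+\frac n2c_n .$$
By Hirzebruch–Riemann–Roch, the supertrace of $D_X$ is therefore
$$\operatorname{str}\bigl(D_X\mid H_m(X)\bigr)=\frac n2\int_Xc_n+m\int_Xc_1c_{n-1}.\tag{3.1}$$

The equivalence need not intertwine $D_X$ and $D_Y$. We show that the discrepancy is the action of an algebraic cycle, whose supertrace cannot be a nonconstant linear function of $m$.

### Cycles

Let $C(X_1,X_2)=\varinjlim_S CH_*(S)_{\mathbb Q}$, where $S$ runs over the complete closed subsets of $T_{X_1X_2}$. A cycle of dimension $n-j$ is said to have *degree $j$*. The refined intersection product on $T_{123}$ defines a composition
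$$\delta\star\gamma=p_{13*}(p_{12}^*\gamma\cdot p_{23}^*\delta).$$

For a complex $E$ on $T_{X_1X_2}$ with complete support $S$, put
$$v(E)=\operatorname{ch}_S(E)\operatorname{td}(X_1)\in C(X_1,X_2),$$
where $\operatorname{ch}_S$ is the localized Chern character. The relative tangent bundle of $p_{13}$ has Todd class $\operatorname{td}(X_2)$. The normal bundle of $\Delta_s\subset T_{XX}$ has Todd class $\operatorname{td}(X)$. Multiplicativity of the localized Chern character and Riemann–Roch with supports [Fu, §§18.1–18.2] thus give
$$v(E'\star E)=v(E')\star v(E),\qquad v(\mathcal O_{\Delta_s})=[\Delta_s].\tag{3.2}$$

### Their action on $H_m$

A codimension $c$ cycle supported on a closed subset $S$ of a smooth variety $T$ has a class in $H^c_S(T,\Omega_T^c)$. This class depends only on its rational equivalence class in $S$. It is compatible with pullback, refined intersection products, and pushforward along maps proper on the support [CR, §3.1].

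When $S$ is complete, we obtain a class $[\gamma]$ in compactly supported Dolbeault cohomology. With the usual normalization, it is the class of the current of integration. We represent it by a smooth compactly supported form.

For $\gamma\in C(X_1,X_2)$ define
$$\gamma_m:H_m(X_1)\to H_m(X_2),\qquad \gamma_m(u)=\mathrm{pr}_{2*}\bigl([\gamma]\wedge t^m\,\mathrm{pr}_1^*u\bigr).$$
Here $\mathrm{pr}_i:T_{X_1X_2}\to X_i$ are the projections, and $\mathrm{pr}_{2*}$ is integration along the fibres. The holomorphic isomorphism $t^m$ changes the coefficient bundle from $\omega_{X_1}^m$ to $\omega_{X_2}^m$.

**Lemma 3.1.**

1. *If $\gamma$ has degree $j$, then $\gamma_m$ shifts $(p,q)$ by $(j,j)$.*
2. *$(\delta\star\gamma)_m=\delta_m\gamma_m$, and $[\Delta_s]$ acts by $s^m$.*
3. *For $\gamma\in C(X,X)$ there are finitely many $a_i\in\mathbb Q$ and $s_i\in\mathbb C^*$ such that $\operatorname{str}(\gamma_m)=\sum_ia_is_i^m$ for all $m\in\mathbb Z$.*

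*Proof.* (1) The cycle has codimension $n+1+j$, and the fibres of $\mathrm{pr}_2$ have dimension $n+1$.

(2) On $T_{123}$ we have $t_{13}=t_{23}t_{12}$. By Fubini's theorem and the compatibilities above, both operators send $u$ to the integral of
$$p_{12}^*[\gamma]\wedge p_{23}^*[\delta]\wedge t_{13}^m\,u$$
along the fibres of $T_{123}\to X_3$. The assertion about $\Delta_s$ is immediate.

(3) By (1), we may assume that $\gamma$ has degree zero. The operator $\gamma_m$ has kernel
$$k_m=\pi_*(t^m[\gamma])\in H^n\bigl(X\times X,\ \Omega^n_{X\times X}\otimes(\omega_X^{-m}\boxtimes\omega_X^m)\bigr).$$
By the Künneth formula, write $k_m=\sum_l u_l\boxtimes w_l$ with homogeneous $u_l\in H_{-m}(X)$ and $w_l\in H_m(X)$ of equal parity. Then $\gamma_m(u)=\sum_l(\int u\wedge u_l)\,w_l$, so
$$\operatorname{str}(\gamma_m)=\sum_l\int_Xu_l\wedge w_l=\int_X\Delta^*k_m=\int_{X\times\mathbb G_m}t^m\,[\gamma]|_{X\times\mathbb G_m}.$$
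The refined restriction of $\gamma$ to $X\times\mathbb G_m$ is represented by a zero-cycle $\sum_i a_i[(x_i,s_i)]$, independent of $m$. The last integral equals $\sum_ia_is_i^m$. ∎

### Proof of Theorem D

Let $\alpha=v(\widetilde P)$ and $\beta=v(\widetilde Q)$. By Lemma 2.1, (3.2) and Lemma 3.1, $\alpha_m$ is a parity-preserving isomorphism with inverse $s^{-m}\beta_m$.

Decompose $\alpha=\sum_j\alpha^{(j)}$ by degree, and put $\alpha'=\sum_jj\,\alpha^{(j)}$. Lemma 3.1(1) gives
$$D_Y\alpha_m-\alpha_mD_X=\alpha'_m .$$
Multiplying by $\alpha_m^{-1}$ and taking supertraces, we obtain
$$\operatorname{str}\bigl(D_Y\mid H_m(Y)\bigr)-\operatorname{str}\bigl(D_X\mid H_m(X)\bigr)=s^{-m}\operatorname{str}\bigl((\beta\star\alpha')_m\bigr).$$

By (3.1), the left side is $a+bm$ with $b=\int_Yc_1c_{n-1}-\int_Xc_1c_{n-1}$. By Lemma 3.1(3), the right side is a finite linear combination of functions $m\mapsto z^m$. The shift $m\mapsto m+1$ acts semisimply on the span of such functions. If $b\neq0$, it does not act semisimply on the span of the shifts of $a+bm$. Hence $b=0$. ∎

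## 4. Hodge structures and fivefolds

We work in families, as Section 6 requires it. Let $f:U\to B$ and $g:V\to B$ be smooth projective morphisms with connected $d$-dimensional fibres, over a smooth connected variety $B$. Assume that they are related by a kernel $P_B\in D^b(U\times_BV)$ that is invertible under convolution over $B$. The base may be a point, and nothing is assumed about canonical bundles.

The class $\operatorname{ch}(P_B)\operatorname{td}(T_{U/B})$ induces an isomorphism of local systems
$$\phi:\bigoplus_kR^kf_*\mathbb Q\longrightarrow\bigoplus_kR^kg_*\mathbb Q.$$
Its components are morphisms of variations of Hodge structure, up to Tate twist. On each fibre, $\phi$ preserves the Mukai pairing [Hu, Proposition 5.44]. In this normalization (see [Ab2]), it preserves
$$\mathcal T(u,v)=\int u^\vee\wedge\bar v\wedge\operatorname{td},\qquad u^\vee=i^{\deg u}u.\tag{4.1}$$

Polarizable rational variations of Hodge structure on $B$ form a semisimple category. Call a simple variation $\mathbb M$ of weight $w$ *normalized* if its Hodge types $(p,q)$ satisfy $p,q\ge0$ and include $(w,0)$. Every simple variation is a Tate twist of a unique normalized one.

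For normalized $\mathbb M$, let $m_r=m_r(\mathbb M,f)$ be the multiplicity of $\mathbb M(-r)$ in $R^{w+2r}f_*\mathbb Q$. It vanishes unless $0\le r\le d-w$. Hard Lefschetz gives
$$m_r=m_{d-w-r}.\tag{4.2}$$

**Lemma 4.1.** *The following numbers are the same for $f$ and $g$:*

1. *$\sum_rm_r$;*
2. *$\sum_r(-1)^rm_r$, if $w\equiv d\pmod2$;*
3. *$m_0$, if $w\le2$ or $w\ge d-2$.*

*Proof.* (1) The map $\phi$ identifies the $\mathbb M$-parts of the two sides, meaning the sums of all subvariations that are Tate twists of $\mathbb M$.

(2) We may write $d-w=2e\geq 0$. Fix $b\in B$. Let $W_r$ be the intersection of $H^{w+r,r}(X_b)$ with the complexified $\mathbb M$-part. It has dimension $hm_r$, where $h=h^{w,0}(\mathbb M)>0$. The map $\phi$ identifies $W=W_0\oplus\dots\oplus W_{2e}$ with its analogue for $g$. It therefore preserves the signature of the Hermitian part of $\mathcal T|_W$, which we now compute.

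Cup product with a relatively ample class is a morphism of variations. So hard Lefschetz and the primitive decomposition hold within $W$. We have $\mathcal T(W_r,W_{r'})=0$ for $r+r'>2e$. For $r+r'=2e$, the pairing is $i^{w+2r}\int u\wedge\bar v$. These blocks are Hermitian-symmetric, and they are perfect by the Hodge–Riemann relations.

The Hermitian part of $\mathcal T|_W$ is thus nondegenerate, and $W_{>e}$ is isotropic with orthogonal $W_{\ge e}$. Its signature equals that of its restriction to $W_e$. The Lefschetz summands of $W_e$ are orthogonal and have dimensions $h(m_r-m_{r-1})$ for $0\le r\le e$. By Hodge–Riemann they are definite of sign $\epsilon(-1)^r$, where $\epsilon$ depends only on $d$ and $w$. By (4.2), the signature is
$$\epsilon h\sum_{r=0}^e(-1)^r(m_r-m_{r-1})=\epsilon h\sum_{r=0}^{2e}(-1)^rm_r .$$

(3) The case $w=0$ is clear. The case $w\ge d-2$ follows from (1), (2) and (4.2).

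For $w=1$, derived equivalent varieties have isogenous Picard varieties, by [PS] and, over an arbitrary field, by [Ho, Appendix]. Applying this over $\mathbb C(B)$ gives $R^1f_*\mathbb Q\cong R^1g_*\mathbb Q$.

For $w=2$ we use [Ab3, Theorem 1 and Proposition 2.1], which state the following. Let $\psi$ be the cohomological transform with kernel $\operatorname{ch}(P_b)\sqrt{\operatorname{td}(X_b\times Y_b)}$, and let $H$ be the class of an ample line bundle on $X_b$. For every $z\in\mathbb C$, the map
$$u\longmapsto e^{-zH}\,\psi^{-1}\bigl(u\cup\psi(e^{zH})\bigr)$$
sends $H^{0,2}(Y_b)$ to $H^{0,2}(X_b)$, and it does so bijectively for $z=i$.

This map is polynomial in $z$, so it is also bijective on $H^{0,2}$ for some integer $z$. Take $H$ to come from a relatively ample line bundle. The degree two component is then a morphism of variations $R^2g_*\mathbb Q\to R^2f_*\mathbb Q$. Its kernel and cokernel have no $(0,2)$ part, so they contain no normalized summand. ∎

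### Proof of Theorem A

Apply Lemma 4.1 with $B$ a point and $d=5$. We must show that all the multiplicities $m_r$ agree for $X$ and $Y$. The number $m_0$ agrees for every weight $w$.

If $w\ge2$, the symmetric sequence $(m_r)$ has at most four terms. It is determined by $m_0$ and its sum.

If $w=1$, the sequence is $(m_0,m_1,m_2,m_1,m_0)$. It is determined by $m_0$, its sum and its alternating sum.

It remains to treat $\mathbb M=\mathbb Q$, whose sequence is $(1,m_1,m_2,m_2,m_1,1)$. Let $\delta_r$ be the difference between the values of $m_r$ for $X$ and $Y$. Lemma 4.1(1) gives $\delta_1+\delta_2=0$. The Libgober–Wood identity [LW] states that
$$\sum_{p,q}(-1)^{p+q}\Bigl(p-\frac n2\Bigr)^2h^{p,q}=\frac n{12}\int c_n+\frac16\int c_1c_{n-1}.\tag{4.3}$$
The Euler number $\int c_n$ is invariant because $\phi$ preserves parity. By Theorem D, the whole right side is invariant. All other Hodge structures contribute equally for $X$ and $Y$, so (4.3) gives $\frac92\delta_1+\frac12\delta_2=0$. Hence $\delta_1=\delta_2=0$. ∎

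## 5. The fibration attached to a kernel

We prove Theorem E. A *chain of length $N$* from $x_0$ to $x_N$ is a sequence $x_0,y_1,x_1,\dots,y_N,x_N$ with $(x_{i-1},y_i)\in Z$ and $(x_i,y_i)\in Z$ for all $i$. Being joined by a chain is an equivalence relation on $X$.

### Step 1: the morphisms

The sets $Z_y\subset X$ form a proper family of connected closed subsets of the normal projective variety $X$. Campana's quotient theorem ([Ca]; [Ko, Theorem IV.4.16]) applies to such a family. It gives a dense open set $U\subset X$ and a proper surjective morphism $f:U\to B$ whose fibres are equivalence classes.

Each $Z_y$ either lies in a fibre of $f$ or is disjoint from $U$. The set $V=\{y:Z_y\subset U\}$ is open and nonempty, and
$$Z_0:=Z\cap(U\times Y)=Z\cap(X\times V)\tag{5.1}$$
is proper and surjective over both $U$ and $V$.

The reduced image of $Z_0$ in $V\times B$ is proper and bijective over $V$. By Zariski's main theorem it is the graph of a morphism $g:V\to B$, and $Z_0\subset U\times_BV$. The map $Z_0\to B$ is proper with connected fibres and $Z_0\to V$ is surjective, so $g$ is proper with connected fibres.

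Shrink $B$ so that it is smooth and affine and $f,g$ are smooth. Their fibres have dimension $d=n-\dim B$.

The irreducible variety $U\times_BU$ is the increasing union, over $N$, of the closed sets of pairs joined by a chain of length $N$. Since $\mathbb C$ is uncountable, there is a single $N$ such that
$$\text{any two points of a fibre of }f\text{ are joined by a chain of length }N.\tag{5.2}$$

### Step 2: canonical bundles and the bound on $d$

For a closed subset $M\subset X$, let $C_M$ be the projective scheme of chains of length $N$ with $x_0\in M$, together with lifts to $\widetilde Z$ of their $2N$ points of $Z$. Composing the isomorphisms $t$ and their inverses along the chain gives
$$x_N^*\omega_X\cong x_0^*\omega_X\quad\text{on }C_M .$$

First take $M$ to be a point of $X_b$. Then $x_N:C_M\to X_b$ is surjective and pulls $\omega_{X_b}\cong\omega_X|_{X_b}$ back to a trivial bundle. Restrict to a subvariety that is generically finite and surjective over $X_b$. The projection formula shows that $\omega_{X_b}$ is torsion. The part of $\widetilde Z$ over $b$ surjects onto $Y_b$ and identifies the two canonical bundles, so the same argument shows that $\omega_{Y_b}$ is torsion. This proves (2).

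It follows that the rational maps defined by powers of $\omega_X$ or $\omega_X^{-1}$ are constant on general fibres of $f$. Hence $\kappa(\omega_X^{\pm1})\le n-d$.

Next take $M$ to be an intersection of $d$ general very ample divisors. It meets every $X_b$, so $x_N:C_M\to X$ is surjective. Since $\dim M=n-d$,
$$x_N^*c_1(X)^{n-d+1}=x_0^*c_1(X)^{n-d+1}=0 .$$
The projection formula now gives $c_1(X)^{n-d+1}=0$ in rational cohomology. This proves (3).

### Step 3: the relative kernel

We descend the kernel using the vanishing of negative Ext groups; compare [LO]. Put $\Lambda=\mathcal O(B)$, $P_0=P|_{U\times V}$ and $Q_0=Q|_{V\times U}$.

By (5.1), $P_0$ and $Q_0$ are inverse under convolution. Convolution with $P_0$ is therefore an equivalence $D_{qc}(U\times U)\to D_{qc}(U\times V)$. It is linear over the first factor and sends $\mathcal O_\Delta$ to $P_0$. Consequently
$$\operatorname{Ext}^{<0}(P_0,P_0)=0,\qquad\operatorname{End}(P_0)=\mathcal O(U)=f^*\Lambda.\tag{5.3}$$
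For $a\in\Lambda$, the function $g^*a$ thus acts on $P_0$ as $f^*a'$ for some $a'\in\Lambda$. The support $Z_0\subset U\times_BV$ surjects onto $B$, so $a'=a$.

Let $I$ be an injective resolution of $P_0$, and put $\mathcal E=\tau_{\le0}\operatorname{Hom}^\bullet(I,I)$. This is a dg algebra over $\Lambda\otimes\Lambda$. We have just shown that $\mathcal E\to H^0(\mathcal E)=\Lambda$ is a quasi-isomorphism, where $\Lambda\otimes\Lambda$ acts on $\Lambda$ by multiplication.

The complex $I$ is a dg module over $\mathcal O_{U\times V}\otimes_{\Lambda\otimes\Lambda}\mathcal E$. Since $f\times g$ is flat, this sheaf of dg algebras maps quasi-isomorphically to $\mathcal O_{U\times_BV}$. Extension of scalars gives $P_B\in D^b(U\times_BV)$ whose pushforward is $P_0$. Construct $Q_B$ in the same way.

The subvarieties $(U\times_BV)\times U$ and $U\times(V\times_BU)$ of $U\times V\times U$ meet transversally. Hence the relative convolution of $P_B$ and $Q_B$ pushes forward to $Q_0\circ P_0\cong\mathcal O_\Delta$. Pushforward by a closed immersion is exact and fully faithful on sheaves, so this relative convolution is itself $\mathcal O_\Delta$. The same holds in the other order. These identities survive any base change, which proves (1). ∎

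## 6. Holomorphic forms

By Theorem E(3), the next statement implies Theorem C.

**Theorem 6.1.** *If $d\le5$ in Theorem E, then $h^{p,0}(X)=h^{p,0}(Y)$ for all $p$.*

*Proof.* For a smooth compactification $\overline U$ with normal crossing boundary, $\operatorname{gr}_F^0H^p(U,\mathbb C)=H^p(\overline U,\mathcal O)$. By birational invariance, this space has dimension $h^{0,p}(X)$.

Saito's decomposition theorem [Sa] for the smooth projective morphism $f$ gives an isomorphism of mixed Hodge structures
$$H^p(U,\mathbb Q)\cong\bigoplus_kH^{p-k}(B,R^kf_*\mathbb Q).$$
The mixed Hodge structure on $H^j(B,\mathbb M)$ depends only on the variation $\mathbb M$. Its Hodge filtration is induced by that of the logarithmic de Rham complex of Deligne's extension. If $\mathbb M$ is normalized, then $F^0$ is the whole complex. Hence $\operatorname{gr}_F^0H^j(B,\mathbb M(-r))=0$ for $r\ge1$, and
$$h^{0,p}(X)=\sum_{\mathbb M\text{ normalized}}m_0(\mathbb M,f)\,\dim\operatorname{gr}^0_FH^{p-w(\mathbb M)}(B,\mathbb M).$$
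The same formula holds for $Y$ and $g$. When $d\le5$, every weight satisfies $w\le2$ or $w\ge d-2$, so Lemma 4.1(3) finishes the proof. ∎

**Remark 6.2.** The equality of Hodge numbers of fivefolds does not depend on the preprint [Ab3], which is needed there only for $h^{2,0}$. If $d\le4$, the proof of Theorem 6.1 does not use [Ab3]. If $d=n=5$, then $c_1=0$ rationally, so $\chi(\mathcal O)=0$, and this determines $h^{2,0}$ from the other $h^{p,0}$. The sum over $p-q=2$ then determines $h^{3,1}$, and (4.3) determines $h^{1,1}$ and $h^{2,2}$ as before.

## 7. Abelian fibres

**Theorem 7.1.** *If the general fibre of $f$ in Theorem E is an abelian variety, possibly a point, then $h^{p,q}(X)=h^{p,q}(Y)$ for all $p,q$.*

*Theorem 7.1 implies Theorem B.* In case (1) we have $d\le1$, so the fibres are points or curves of genus one.

In case (2), the Albanese map of $X$ is generically finite on a general $X_b$. Otherwise, through a general point of a general Albanese fibre there would pass a curve in that fibre on which $\omega_X$ has degree zero, contradicting bigness. So $X_b$ carries $d$ holomorphic one-forms with nonzero wedge product. Since $\omega_{X_b}$ is torsion, this product vanishes nowhere. Thus $X_b$ has trivial tangent bundle and is an abelian variety. ∎

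We prove Theorem 7.1 by comparing point counts over finite fields. We use Rouquier's theorem ([Ro, Théorème 4.18]; see also [PS]). Over an algebraically closed field, conjugation by an equivalence $D^b(S)\simeq D^b(S')$ induces an isomorphism of algebraic groups
$$\operatorname{Aut}^0_S\times\operatorname{Pic}^0_S\cong\operatorname{Aut}^0_{S'}\times\operatorname{Pic}^0_{S'},$$
where $(a,L)$ acts as $a_*(-\otimes L)$. If the kernel is defined over a field of characteristic zero, this isomorphism is Galois equivariant, so it descends to that field.

### Two facts over $p$-adic fields

Let $F$ be a finite extension of $\mathbb Q_p$. For an abelian variety $A$ over $F$, Tate duality [Mi, Corollary I.3.4] says that the pairing
$$\widehat A(F)\times H^1(F,A)\longrightarrow\operatorname{Br}(F)=\mathbb Q/\mathbb Z$$
is perfect. Here $\widehat A(F)=\operatorname{Ext}^1(A,\mathbb G_m)$, and the pairing is given by the connecting map of the extension.

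**Lemma 7.2.** *Let $S$ and $S'$ be torsors under abelian varieties $A$ and $A'$ over $F$, related by a Fourier–Mukai equivalence $\Phi$ over $F$. If $S(F)\ne\emptyset$, then $S'(F)\neq\emptyset$.*

The analogue over number fields is false [AAFH].

*Proof.* Let $\xi'\in\widehat{A'}(F)$. Under Rouquier's isomorphism, $(0,\xi')$ corresponds to a rational point $(a,\xi)$ of $A\times\widehat A$. Since $S$ has a rational point, $\xi$ is represented by a line bundle $L$ on $S$.

The functor $\Phi\circ a_*(-\otimes L)\circ\Phi^{-1}$ is defined over $F$. Over $\overline F$ it becomes tensor product with $\xi'$. It therefore sends $\mathcal O_{S'}$ to a line bundle $L'$ on $S'$ representing $\xi'$.

The lifts to $L'$ of the translations of $S'$ form an extension of $A'$ by $\mathbb G_m$, with class $\pm\xi'$. The complement of the zero section of $L'$ is a torsor under this extension, and it lifts the torsor $S'$. So $[S']$ pairs to zero with $\xi'$. As $\xi'$ was arbitrary, Tate duality gives $[S']=0$. ∎

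Write $\operatorname{vol}(S,\sigma)=\int_{S(F)}|\sigma|$ for a top form $\sigma$. The next lemma follows the argument of [GWZ].

**Lemma 7.3.** *Let $\lambda:A\to\widehat A$ be a polarization over $F$ of degree prime to $p$, and let $\widehat\sigma$ be a nonzero invariant top form on $\widehat A$. Then $\operatorname{vol}(A,\lambda^*\widehat\sigma)=\operatorname{vol}(\widehat A,\widehat\sigma)$.*

*Proof.* Put $G=\ker\lambda$ and $c=[\widehat A(F):\lambda A(F)]$. By change of variables, the ratio of the two volumes is $|G(F)|/c$. There is an exact sequence
$$0\to\widehat A(F)/\lambda A(F)\to H^1(F,G)\to\ker\bigl(H^1(F,A)\to H^1(F,\widehat A)\bigr)\to0 .$$
Since $\lambda$ is self-dual, Tate duality shows that the outer terms are dual. Hence $|H^1(F,G)|=c^2$.

The group $G$ is its own Cartier dual and has order prime to $p$. Local duality and the Euler characteristic formula [Mi, §I.2] give
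$$|H^1(F,G)|=|H^0(F,G)|\,|H^2(F,G)|=|G(F)|^2.$$
Thus $c=|G(F)|$. ∎

### Proof of Theorem 7.1

We shrink $B$ freely. A derived partner of an abelian variety is abelian [HN]. So we may assume that $U$ and $V$ are torsors under abelian schemes $A$ and $A'$ over $B$.

**Step 1: matching the volume forms.** After shrinking, choose generators $\sigma$ of $\omega_{U/B}$, $\sigma'$ of $\omega_{V/B}$ and $\tau$ of $\omega_B$. Put $\eta=\sigma\wedge\tau$ and $\eta'=\sigma'\wedge\tau$.

In these trivializations $\theta$ is an automorphism of $P_0$, hence a unit on $B$ by (5.3). Rescale $\sigma'$ so that this unit is $1$. The construction of $\widetilde P$ then gives
$$t(\eta)=\eta'\quad\text{on the part of }\widetilde Z\text{ over }U\times V.\tag{7.1}$$

We claim that $\phi(\sigma_b)=a\,\sigma'_b$ for a constant $a$ independent of $b$. The class $\operatorname{ch}(P_B)\operatorname{td}(T_{U/B})$ is represented by a rational cycle supported on $Z_0$. Only its $n$-dimensional components act nontrivially on $H^{d,0}(X_b)$.

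Let $\Gamma$ be such a component. Lift it to $\widetilde Z$ by (7.1), and let $\Gamma'$ be a resolution of the closure of the lift. Write $p_1:\Gamma'\to X$ and $p_2:\Gamma'\to Y$ for the projections. The map
$$p_2^*\omega_Y\xrightarrow{\ t^{-1}\ }p_1^*\omega_X\longrightarrow\omega_{\Gamma'}$$
gives, by adjunction and the trace $p_{2*}\omega_{\Gamma'}\to\omega_Y$, an endomorphism of $\omega_Y$. The trace is zero if $p_2$ is not dominant. Since $Y$ is projective, this endomorphism is a constant $a_\Gamma$.

By (7.1), $p_{2*}p_1^*\eta=a_\Gamma\eta'$ on $V$. Cancelling $\tau$ shows that the correspondence $\Gamma_b$ sends $\sigma_b$ to $a_\Gamma\sigma'_b$ for general $b$. Summing over the components proves the claim for general $b$, and hence for all $b$ by continuity.

Since $\phi$ preserves (4.1), we conclude that
$$\int_{X_b(\mathbb C)}|\sigma_b\wedge\overline{\sigma_b}|=|a|^2\int_{Y_b(\mathbb C)}|\sigma'_b\wedge\overline{\sigma'_b}|.\tag{7.2}$$

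**Step 2: Rouquier's isomorphism has constant Jacobian.** Apply Rouquier's theorem over $\mathbb C(B)$ and shrink $B$. This gives an isomorphism
$$\rho:A\times_B\widehat A\xrightarrow{\ \sim\ }A'\times_B\widehat{A'}.$$
Choose polarizations $\lambda$ of $A$ and $\lambda'$ of $A'$. Regard $\sigma,\sigma'$ as invariant forms on $A,A'$. Define $\widehat\sigma,\widehat\sigma'$ by $\lambda^*\widehat\sigma=\sigma$ and $\lambda'^*\widehat\sigma'=\sigma'$. Then
$$\rho^*(\sigma'\wedge\widehat\sigma')=u\,\sigma\wedge\widehat\sigma\tag{7.3}$$
for a unit $u$ on $B$.

The complex volume of $(\widehat A_b,\widehat\sigma_b)$ is that of $(A_b,\sigma_b)$ divided by $\deg\lambda$, and similarly for $A'$. Comparing complex volumes in (7.3) and using (7.2) shows that $|u|$ is constant. Since $u$ is holomorphic, it is constant.

**Step 3: spreading out.** Choose a finitely generated subring $R\subset\mathbb C$, smooth over $\mathbb Z$, over which all the data above are defined. After localizing $R$, we may assume the following.

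* $X$ and $Y$ are smooth and projective over $R$, and $U$ and $V$ are dense in every fibre.
* $B$ is smooth over $R$, the torsor structures and $\rho$ are defined over $R$, and $P_B$ is invertible.
* The forms $\sigma,\sigma',\tau$ are generators, and (7.3) holds.
* The numbers $u$, $\deg\lambda$ and $\deg\lambda'$ are units in $R$.
* $\widetilde Z\subset T_{XY}$ is proper over $R$ and surjects onto $X$ and $Y$.
* The constructible conditions (5.1), $Z_0\subset U\times_BV$, (5.2) and (7.1) hold in every geometric fibre over $R$.

Take any homomorphism $R\to\mathbb F_q$ to a finite field. By smoothness it lifts to the Witt vectors $\mathfrak o=W(\mathbb F_q)$. Base change everything to $\mathfrak o$, and let $F$ be its fraction field.

**Step 4: the integral norms agree.** A point $x\in U(\overline F)$ extends to a point of $X$ over the valuation ring of $\overline F$. Let $\|\eta\|(x)$ be the absolute value of $\eta(x)$ relative to an integral generator of $x^*\omega_X$. Define $\|\eta'\|$ on $V(\overline F)$ in the same way.

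Let $(x,y,t)\in\widetilde Z(\overline F)$ lie over $U\times V$. Since $\widetilde Z$ is proper, this point extends to an integral point of $T_{XY}$. So $t$ takes an integral generator to an integral generator. By (7.1), $\|\eta\|(x)=\|\eta'\|(y)$.

By (5.2), there is therefore a function $e:B(\overline F)\to\mathbb R_{>0}$ with
$$\|\eta\|=e\circ f,\qquad\|\eta'\|=e\circ g .$$

**Step 5: integration.** The canonical measure on $X(F)$ has total mass $q^{-n}\,\#X(\mathbb F_q)$ [We, Theorem 2.2.5]. On $U(F)$ it equals $|\eta|/\|\eta\|$, and the complement of $U(F)$ has measure zero. Fubini's theorem gives
$$q^{-n}\,\#X(\mathbb F_q)=\int_{B(F)}\frac{\operatorname{vol}(X_b,\sigma_b)}{e(b)}\,|\tau|,\qquad q^{-n}\,\#Y(\mathbb F_q)=\int_{B(F)}\frac{\operatorname{vol}(Y_b,\sigma'_b)}{e(b)}\,|\tau|.$$

Fix $b\in B(F)$. By Lemma 7.2 and its mirror image for the inverse equivalence, either both fibres have no $F$-point or both torsors are trivial. In the first case both volumes vanish. In the second case, Lemma 7.3, (7.3) and $|u|_F=1$ give
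$$\begin{aligned}\operatorname{vol}(X_b,\sigma_b)^2&=\operatorname{vol}(A_b\times\widehat A_b,\ \sigma_b\wedge\widehat\sigma_b)\\&=\operatorname{vol}(A'_b\times\widehat{A'_b},\ \sigma'_b\wedge\widehat\sigma'_b)=\operatorname{vol}(Y_b,\sigma'_b)^2 .\end{aligned}$$
Hence $\#X(\mathbb F_q)=\#Y(\mathbb F_q)$ for every homomorphism $R\to\mathbb F_q$.

By Katz's theorem [Kat], two complex varieties whose models over such a ring have the same point counts over all finite fields have the same Hodge–Deligne polynomial. Since $X$ and $Y$ are smooth and projective, their Hodge numbers agree. ∎

## 8. What remains in dimension six

Let $n=6$ and $c_1(X)\ne0$ in $H^2(X,\mathbb Q)$. Put $\delta^{p,q}=h^{p,q}(X)-h^{p,q}(Y)$. Theorems C and D, identity (4.3), and the invariant sums and alternating sums along the diagonals $p-q=k$ give
$$\delta^{1,1}=\delta^{2,1}=-\delta^{3,2}=-\tfrac12\delta^{3,3}.$$
Up to the symmetries of the Hodge diamond, all other differences vanish. For these sixfolds the conjecture is thus reduced to the invariance of $b_2$. For sixfolds with $c_1=0$, our methods also leave $h^{3,0}$ undetermined.
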